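\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{Condition}{Condition}

\def\RR{\mathbb{R}}
\def\var{\mathrm{var}}
\def\Per{\mathrm{Per}}
\def\pf{\noindent{\it Proof.\ }}
\def\epf{\quad $\blacksquare$}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title{Optimal estimation for truncated linear regression models with an unknown survival set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In truncated regression, a unit enters the sample only when its response lies in a survival set. When this set is unknown, the existing polynomial time methods first estimate it, and the optimal sample size has been an open problem. In this paper, we determine that sample size. For $d$ covariates, normal errors, and a survival set that is a union of $k$ intervals, we estimate the regression coefficients and the error variance to accuracy $\epsilon$, in polynomial time, from a sample of order $d/\epsilon^2+\sqrt{k}/\epsilon^{3/2}$. We prove that this order cannot be improved. More generally, for responses of fixed dimension $q$ and survival sets of Gaussian surface area at most $\Gamma$, the minimax rate is $\sqrt{d/n}+(\Gamma^q/n^2)^{1/(q+2)}$. The covariates need only four moments. If the error covariance is known, the slopes can be estimated at the parametric rate with no restriction on the boundary of the set. Our method rests on the fact that selection on the response leaves the natural parameter of an exponential family unchanged. It uses near ties among the responses and never estimates the survival set.
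\end{abstract}

\noindent{\it Keywords:} Minimax rate; Pairwise likelihood; Prior probability shift; Selection bias; Truncated regression

\section{Introduction}\label{sec-intro}

Many datasets contain only the units whose outcome has passed some filter. Income studies may enrol only households below an earnings limit \citep{HW77}, and instruments report signals only within their working range. Least squares is biased for such data. If the survival set $S$, the set of responses that pass the filter, is known, the bias can be removed by maximum likelihood \citep{Amemiya73}. For a general known $S$, \citet{DGTZ19} gave a polynomial time estimator with a nearly parametric rate, and \citet{DSYZ21} allowed the error variance to be unknown.

The problem is much harder when $S$ is unknown. \citet{DGTZ18} showed that a normal mean cannot then be recovered without assumptions on $S$. \citet{KTZ19} introduced two such assumptions, a bound on the Vapnik--Chervonenkis (VC) dimension and a bound on the Gaussian surface area. For a univariate normal sample truncated to $k$ intervals, their VC bound shows that $1/\epsilon^2+k/\epsilon$ observations suffice for accuracy $\epsilon$, up to logarithmic factors. For regression on $d$ Gaussian covariates, \citet{LMZ24} gave a method that needs $d^{\,\mathrm{poly}(1/\epsilon)}$ observations and operations. The best result for regression that we know is that of \citet{KMKC26}; see also the recent account in \citet{LowDeg26}. For sub-Gaussian covariates, a known error variance and $k$ intervals, it reduces the cost to a polynomial in $dk/\epsilon$, by learning $S$ from the observed responses. These works leave open how many observations are needed, even when the model contains only an intercept, and whether $S$ has to be learned at all.

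Our starting point comes from transfer learning. \citet{LYCQ24} studied a generalized linear model whose conditional density is multiplied by an unknown selection function $\pi(y)$. They observed that the result is again an exponential family with the same natural parameter, because $\pi$ is absorbed in the carrier measure. From this they obtained a monotone mean and an estimating equation that does not require an estimate of $\pi$. That equation determines the direction of the coefficient vector, and a second, unselected sample supplies the rest.

Truncation is the case $\pi=1_S$, but there is no unselected sample. We use instead the fact that the invariance holds for every $\pi$, so that we may impose a further selection of our own. Two responses that have already been observed lie in $S$, and small neighbourhoods of them usually do too. For the later units whose responses fall in these neighbourhoods, the selection rule is therefore almost known. Which of the two neighbourhoods such a unit falls in follows, approximately, a logistic model that contains all the regression parameters. The neighbourhoods need only cover a vanishing part of $S$.

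This leads to a solution of the problem. For $q$-dimensional responses and sets of Gaussian surface area at most $\Gamma$, we show that the minimax rate is
\begin{equation}\label{eq-rate}
r_n=\sqrt{d/n}+\rho_n,\qquad \rho_n=\left(\Gamma^q/n^2\right)^{1/(q+2)},
\end{equation}
and that it is attained in polynomial time. There are no logarithmic factors. The constants depend on $q$ and on fixed bounds for the model, but not on $n$, $d$ or $\Gamma$. For $k$ intervals, the optimal sample size is of order $d/\epsilon^2+\sqrt k/\epsilon^{3/2}$. In particular, consistent estimation is possible from far fewer observations than there are intervals.

Several of our tools are known. The removal of $\pi$ by conditioning on pairs is due to \citet{Kalb78} and \citet{LQ00}; it was applied to selected data by \citet{Chan13} and analysed in high dimensions by \citet{NZL17}. It gives no information on the intercept or the error variance. Statistics based on close pairs are familiar from quadratic functionals \citep{BR88}, from uniformity testing on an unknown support \citep{BC17}, and, with other kernels, from the detection of truncation \citep{DLNS24}. We also use the small-ball method \citep{Mendelson15}, selection by pairwise tests \citep{Birge06,LM20}, and the second moment method for lower bounds \citep{IS03}. The lower bounds of \citet{DGTZ18} and \citet{KTZ19} also hide the mean behind a random set. To our knowledge, the criterion based on near ties, the rate \eqref{eq-rate} and the matching lower bound are new.

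Section \ref{sec-method} describes the model and the estimator. Section \ref{sec-theory} gives the upper and lower bounds, and Section \ref{sec-cases} works out two special cases. Section \ref{sec-dis} discusses the limits of the results. The proofs of the theorems are in the Appendix.

\section{Estimation Method}\label{sec-method}

Suppose that in the population
\[
Y^\circ=W_0X^\circ+\xi,\qquad \xi\sim N(0,\Omega_0^{-1}),
\]
where $Y^\circ\in\RR^q$, and $X^\circ\in\RR^d$ is independent of $\xi$ and has an unknown distribution $F$. An intercept is represented by a constant coordinate of $X^\circ$. A unit is recorded with probability $\pi(Y^\circ)$, where $\pi:\RR^q\to[0,1]$ is measurable and unknown. Let $\alpha=E\pi(Y^\circ)>0$, and let $\phi_0$ be the density of $\xi$. The data are $n$ independent copies of a pair $(X,Y)$ with distribution
\begin{equation}\label{eq-law}
\alpha^{-1}\pi(y)\,\phi_0(y-W_0x)\,dy\,F(dx).
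\end{equation}
We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\ip{\cdot}{\cdot}$ for the Frobenius norm and inner product of matrices or of pairs of matrices. Throughout, $B\ge1$ is the known bound in the conditions of Section \ref{sec-theory}.

The natural parameter is $\gamma_0=(\Theta_0,\Omega_0)$ with $\Theta_0=\Omega_0W_0$, since
\begin{equation}\label{eq-natural}
\phi_0(y-W_0x)=h_0(x)\exp\left(y^T\Theta_0x-y^T\Omega_0y/2\right)
\end{equation}
for a positive function $h_0$. As in \citet{LYCQ24}, the factor $\pi(y)$ in \eqref{eq-law} does not alter it.

We use this in two ways. Let $\ell(s)=\log(1+e^{-s})$. First, for an independent copy $(X',Y')$ of $(X,Y)$, put $Z=(Y-Y')(X-X')^T$. Second, let $A$ and $A'$ be independent copies of $Y$, independent of $X^\circ$; we call them anchors. Put $R=2\sqrt q\,B^2$ and
\[
\omega(a,a')=I(|a|\le R,\ |a'|\le R),\qquad
V(x,a,a')=\left((a-a')x^T,\ -\tfrac12(aa^T-a'a'^T)\right).
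\]
For $\gamma=(\Theta,\Omega)$ with $\Omega$ symmetric, define
\begin{equation}\label{eq-M}
M(\gamma)=\alpha^{-1}E\left[\omega(A,A')\,\phi_0(A-W_0X^\circ)\,\ell\big(\ip{\gamma}{V(X^\circ,A,A')}\big)\right].
\end{equation}

\begin{prop}\label{prop-1}
Assume $E|X^\circ|^2<\infty$. For every selection function $\pi$,
\[
E\left\{Z\,\ell'(\ip{\Theta_0}{Z})\right\}=0\qquad\text{and}\qquad\nabla M(\gamma_0)=0.
\]
\end{prop}

\pf Let $Q$ be a finite measure on a Euclidean space, with a finite first moment, such that $\int g(-v)\,dQ(v)=\int g(v)e^{-\ip{\theta}{v}}dQ(v)$ for all $g\ge0$. Since $\ell'(-s)e^{-s}=\ell'(s)$,
\[
\int v\,\ell'(\ip{\theta}{v})\,dQ=\int(-v)\,\ell'(-\ip{\theta}{v})\,e^{-\ip{\theta}{v}}dQ=-\int v\,\ell'(\ip{\theta}{v})\,dQ,
\]
so this integral is zero. By \eqref{eq-law} and \eqref{eq-natural}, exchanging $y$ and $y'$ changes the sign of $Z$ and multiplies the joint density of $(X,Y,X',Y')$ by $e^{-\ip{\Theta_0}{Z}}$. Thus the distribution of $Z$ is such a measure, with $\theta=\Theta_0$. Likewise, exchanging $a$ and $a'$ changes the sign of $V$ and multiplies the weight $\omega(a,a')\phi_0(a-W_0x)$ by $e^{-\ip{\gamma_0}{V}}$. Thus the weighted distribution of $V$ in \eqref{eq-M} is such a measure, with $\theta=\gamma_0$. \epf

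\medskip
The first identity leads to the pairwise criterion of \citet{LQ00},
\[
L_1(\Theta)=\frac1m\sum_{i=1}^m\ell(\ip{\Theta}{Z_i}),
\]
computed from $m$ disjoint pairs of observations. It involves neither $\Omega$ nor an intercept.

The second identity involves all the parameters, and for $\pi=1_S$ we can estimate $M$ from near ties. Let $K_b$ be the uniform density on the ball $\{|h|\le b\}$. Given $3m$ observations, use the responses of $2m$ of them as anchors $(A_i,A_i')$, and denote the others by $(X_j,Y_j)$. Define
\begin{equation}\label{eq-L2}
L_2(\gamma)=\frac1{m^2}\sum_{i=1}^m\sum_{j=1}^mK_b(Y_j-A_i)\,\omega(A_i,A_i')\,\ell\big(\ip{\gamma}{V(X_j,A_i,A_i')}\big).
\end{equation}
The ball of radius $b$ around an anchor is mostly inside $S$, so $S$ drops out of the mean of $L_2$, apart from a bias of order $\Gamma b$. The expected number of nonzero terms is of order $n^2b^q$ at most. This is too few to estimate $qd$ coefficients at the rate \eqref{eq-rate}. We therefore use $L_1$ to reduce the problem to a fixed number of unknowns, and $L_2$ to determine those.

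Fix $b\in(0,1]$, and put
\[
p=\frac{q(q+3)}2,\qquad J=2p+1,\qquad m=\left\lfloor\frac n{3J+3}\right\rfloor,\qquad \zeta=\sqrt{d/n}+(n^2b^q)^{-1/2}.
\]
We assume $m\ge1$. The three steps below use disjoint parts of the data.

\begin{itemize}
\item[] {\bf Step 1.} Compute the mean $\bar X$ of $m$ covariate vectors, and let $u=\bar X/|\bar X|$. If $\bar X=0$, let $u$ be any unit vector.

\item[] {\bf Step 2.} Identify a pair $(t,\Omega)$, with $t\in\RR^q$ and $\Omega$ symmetric, with a point of $\RR^p$ through $t$ and the upper triangle of $\Omega$. Let $\mathcal T$ consist of the points of the lattice $(0,I_q)+\zeta\mathbb Z^p$ for which $|t|\le2B^2$ and the eigenvalues of $\Omega$ lie in $[1/(2B),2B]$. For each such $t$, let $\widehat\Theta(t)$ minimize $L_1$, up to an additive error $1/m$, over the convex set
\begin{equation}\label{eq-feasible}
\left\{\Theta:\ \Theta u=t,\ \|\Theta-tu^T\|\le B^2\right\}.
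\end{equation}
The candidates are the pairs $(\widehat\Theta(t),\Omega)$ with $(t,\Omega)\in\mathcal T$.

\item[] {\bf Step 3.} Compute $L_2$ on each of $J$ blocks of $3m$ observations. Say that $\gamma$ beats $\gamma'$ if $L_2(\gamma)<L_2(\gamma')$ on at least $p+1$ blocks. Let $D(\gamma)$ be the largest distance from $\gamma$ to a candidate that beats it, with $D(\gamma)=0$ if there is none. Let $\widehat\gamma=(\widehat\Theta,\widehat\Omega)$ be a candidate that minimizes $D$, and put $\widehat W=\widehat\Omega^{-1}\widehat\Theta$.
\end{itemize}

\section{Theoretical Properties}\label{sec-theory}

We first need a measure of the size of the boundary of $S$. Let $\varphi_q$ be the standard normal density on $\RR^q$, and let $|D1_S|$ be the total variation measure of the distributional gradient of $1_S$. The Gaussian surface area of $S$ is
\[
\Per(S)=\int\varphi_q\,d|D1_S|,
\]
taken to be infinite if $1_S$ is not locally of bounded variation. For a piecewise smooth boundary, it is the integral of $\varphi_q$ over $\partial S$. A union of $k$ intervals in $\RR$ has $\Per(S)\le 2k/\sqrt{2\pi}\le k$.

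Our results use the following conditions.

\begin{Condition}\label{C1}
The survival probability satisfies $\alpha\ge1/B$.
\end{Condition}

\begin{Condition}\label{C2}
$\|W_0\|\le B$, and the eigenvalues of $\Omega_0$ lie in $[1/B,B]$.
\end{Condition}

\begin{Condition}\label{C3}
For every unit vector $v\in\RR^d$, $E(v^TX^\circ)^4\le B$ and $E(v^TX)^2\ge1/B$.
\end{Condition}

\begin{Condition}\label{C4}
$\pi=1_S$ for a Borel set $S$ with $\Per(S)\le\Gamma$, where $\Gamma\ge1$.
\end{Condition}

\begin{remark}
Condition \ref{C3} allows discrete and heavy-tailed covariates, and its first part holds for sub-Gaussian ones. Its second part concerns the uncentred second moments. It therefore allows a constant covariate, and also a linear combination of covariates that is nearly constant.
\end{remark}

Theorem \ref{thm-slopes} treats the slopes and does not use Condition \ref{C4}. For a matrix $H$, let $H_{2:d}$ denote $H$ without its first column.

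\begin{theorem}\label{thm-slopes}
Assume Conditions \ref{C1}--\ref{C3}, and suppose that the first coordinate of $X^\circ$ equals one. Let $\check\Theta=\widehat\Theta(0)$ be computed as in Step 2, with $u=(1,0,\ldots,0)^T$ and $m=\lfloor n/2\rfloor\ge1$. For every $\delta\in(0,1)$ there is a constant $C$, depending only on $B$ and $\delta$, such that with probability at least $1-\delta$,
\[
\big\|(\check\Theta-\Theta_0)_{2:d}\big\|\le C\sqrt{qd/n}.
\]
If $\Omega_0$ is known, $\Omega_0^{-1}\check\Theta_{2:d}$ estimates the slopes $(W_0)_{2:d}$ at the same rate.
\end{theorem}

The estimator in Theorem \ref{thm-slopes} is the classical one. The point of the theorem is that the bound is uniform over all selection functions with $\alpha\ge1/B$. The impossibility result of \citet{DGTZ18} thus does not extend to the slopes. The next two theorems, which are our main results, cover all the parameters.

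\begin{theorem}\label{thm-upper}
Assume Conditions \ref{C1}--\ref{C4}, and let $\delta\in(0,1)$. There is a constant $C$, depending only on $B$, $q$ and $\delta$, for which the following hold.
\begin{itemize}
\item[(1)] For every $b\in(0,1]$, with probability at least $1-\delta$,
\[
\|\widehat W-W_0\|+\|\widehat\Omega-\Omega_0\|\le C\left\{\sqrt{d/n}+(n^2b^q)^{-1/2}+\Gamma b\right\}.
\]
\item[(2)] For $b=(\Gamma n)^{-2/(q+2)}$, this bound is at most $2Cr_n$, with $r_n$ as in \eqref{eq-rate}.
\item[(3)] For fixed $B$ and $q$, the expected number of operations on real numbers needed to compute the estimator is polynomial in $n$ and $d$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm-lower}
There are positive constants $B_0$ and $c$, depending only on $q$, with the following property. Let $B\ge B_0$, $n\ge1$, $d\ge1$ and $\Gamma\ge1$.
\begin{itemize}
\item[(1)] For every estimator $\widetilde W$, there is a model satisfying Conditions \ref{C1}--\ref{C4} under which
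\[
P\left\{\|\widetilde W-W_0\|\ge c\min(1,r_n)\right\}\ge1/4.
\]
\item[(2)] This model can be chosen with $\Omega_0=I_q$ and with $X^\circ$ consisting of a one followed by $d-1$ independent standard normal variables. If $q=1$ and $\Gamma=k$ is an integer, $S$ can be chosen as a union of at most $k$ intervals.
\end{itemize}
\end{theorem}

\begin{remark}
The choice $b=(nd)^{-1/q}$ does not require knowledge of $\Gamma$. By Part (1) of Theorem \ref{thm-upper}, it gives the rate $\sqrt{d/n}$ whenever $\rho_n\le\sqrt{d/n}$, which is the range in which the minimax rate is parametric.
\end{remark}

\section{Two Special Cases}\label{sec-cases}

In this section, $B\ge B_0$ and $q$ are fixed, and $\epsilon$ is below a sufficiently small constant. The sample complexity is the smallest $n$ for which some estimator has error at most $\epsilon$ with probability at least $0.9$, under every model in the class considered.

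\subsection{Unions of Intervals}

Taking $q=1$ and $\Gamma=k$ in Theorems \ref{thm-upper} and \ref{thm-lower} gives the following answer for the problem of \citet{KMKC26}.

\begin{corollary}
Under Conditions \ref{C1}--\ref{C3}, with a scalar response truncated to an unknown union of at most $k$ intervals, the sample complexity for the regression coefficients is of exact order
\[
\frac d{\epsilon^2}+\frac{\sqrt k}{\epsilon^{3/2}},
\]
whether or not the error variance is known. It is attained in polynomial time.
\end{corollary}

Not knowing $S$ thus has no effect on the rate as long as $k$ is at most of order $d^{3/2}n^{1/2}$. Uniformly consistent estimation is possible if and only if $d=o(n)$ and $k=o(n^2)$.

\subsection{Truncated Normal Samples}

With $d=1$ and $X^\circ=1$, we obtain the problem of \citet{KTZ19} in a fixed dimension.

\begin{corollary}
Under Conditions \ref{C1}, \ref{C2} and \ref{C4}, the sample complexity for the mean and covariance of a $q$-variate normal distribution truncated to an unknown set is of exact order
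\[
\frac1{\epsilon^2}+\frac{\Gamma^{q/2}}{\epsilon^{1+q/2}}.
\]
\end{corollary}

For $k$ intervals, the term $\sqrt k/\epsilon^{3/2}$ is the geometric mean of the two terms in the earlier bound $1/\epsilon^2+k/\epsilon$. For a fixed $\Gamma$, the minimax rate is $n^{-1/2}$ when $q\le2$ and $n^{-2/(q+2)}$ when $q\ge3$.

\section{Discussion}\label{sec-dis}

We have found the minimax rate for normal linear regression under an unknown truncation of the response, and a polynomial time estimator that attains it. The invariance of the natural parameter under selection divides the problem into two parts. All but a fixed number of coordinates can be estimated by comparing pairs of units. The remaining ones depend on the boundary of $S$ and are estimated from near ties. With the optimal bandwidth, the neighbourhoods of the anchors have total volume at most of order $nb^q=1/(n\rho_n^2)$. When $\rho_n$ is much larger than $n^{-1/2}$, they cover almost none of $S$.

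Several questions remain. First, our constants are not sharp and may grow exponentially with a power of $B$. We have not determined the optimal dependence on the survival probability or the signal strength, and we have not studied numerical performance. Second, the optimal bandwidth uses $\Gamma$ outside the parametric range, and the price of adapting to $\Gamma$ there is unknown. Third, Theorems \ref{thm-upper} and \ref{thm-lower} treat $q$ as fixed. For growing $q$, there are computational barriers even without covariates \citep{DKPZ24}. Finally, the argument of Proposition \ref{prop-1} applies to other exponential families, but we have proved rates only for normal errors.

\section*{Appendix: Proofs of Theorems \ref{thm-slopes}--\ref{thm-lower}}

The letters $c$ and $C$ denote positive constants that may change from line to line. In Section A.1 they depend only on $B$ and $\delta$, in Section A.2 also on $q$, and in Section A.3 only on $q$.

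Under Conditions \ref{C1} and \ref{C2}, we have $\|\Theta_0\|\le B^2$ and
\begin{equation}\label{eq-dom}
Eg(X,Y)\le B\,Eg(X^\circ,Y^\circ)\qquad\text{for all }g\ge0.
\end{equation}
Apply Condition \ref{C3} to the rows of a $q\times d$ matrix $H$. Minkowski's inequality and \eqref{eq-dom} give, respectively,
\begin{equation}\label{eq-mom}
E|HX^\circ|^4\le B\|H\|^4,\qquad E|HX^\circ|^2\ge B^{-2}\|H\|^2.
\end{equation}
We also use that $|\ell'|\le1$, that $0<\ell''\le1/4$, and that $\ell''$ is bounded away from zero on bounded sets.

\subsection*{A.1\quad The Pairwise Criterion and Theorem \ref{thm-slopes}}

\begin{lemma}\label{lem-pair}
Assume Conditions \ref{C1}--\ref{C3}. Let $u$ be a nonrandom unit vector such that
\begin{equation}\label{eq-u}
\var(v^TX)\ge|v|^2/(2B)\qquad\text{for all }v\perp u,
\end{equation}
and let $t$ be nonrandom with $|t|\le2B^2$. With probability at least $1-\delta$, every $\widehat\Theta(t)$ as in Step 2 satisfies
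\[
\|\widehat\Theta(t)-\Theta_0\|\le C\left(\sqrt{qd/m}+|t-\Theta_0u|\right).
\]
\end{lemma}

\pf The set \eqref{eq-feasible} is bounded, so we may assume that $m/(qd)$ exceeds a large constant. The matrix $\Theta_*=\Theta_0+(t-\Theta_0u)u^T$ belongs to this set, and $\|\Theta_*-\Theta_0\|=|t-\Theta_0u|$.

We first bound the gradient at $\Theta_*$. By \eqref{eq-dom}, the distribution of two recorded units is at most $B^2$ times that of two population units. For population units, with $U=X^\circ-X^{\circ\prime}$,
\begin{equation}\label{eq-Zpop}
\ip HZ=(W_0U)^THU+(\xi-\xi')^THU.
\end{equation}
Hence \eqref{eq-mom} gives
\begin{equation}\label{eq-Z2}
E\ip HZ^2\le C\|H\|^2,\qquad\text{and so}\qquad E\|Z\|^2\le Cqd.
\end{equation}
By Proposition \ref{prop-1} and \eqref{eq-Z2}, for $\|H\|=1$,
\[
|\ip{E\nabla L_1(\Theta_*)}{H}|\le\tfrac14E\big|\ip HZ\ip{\Theta_*-\Theta_0}Z\big|\le C|t-\Theta_0u|.
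\]
The variances of the entries of $\nabla L_1(\Theta_*)$ sum to at most $E\|Z\|^2/m$. Therefore, with probability at least $1-\delta/2$,
\begin{equation}\label{eq-grad}
\|\nabla L_1(\Theta_*)\|\le C\left(\sqrt{qd/m}+|t-\Theta_0u|\right).
\end{equation}

We next bound the curvature. Let $\|H\|=1$ and $Hu=0$. By \eqref{eq-u}, $E|H(X-X')|^2\ge1/B$, and by \eqref{eq-dom} and \eqref{eq-mom}, $E|H(X-X')|^4\le C$. The Paley--Zygmund inequality gives a constant $\kappa>0$ such that
\[
P\left\{|H(X-X')|^2\ge1/(2B)\right\}\ge4\kappa.
\]
Given covariates with $|HU|^2\ge1/(2B)$, the variable \eqref{eq-Zpop} is normal with variance at least $B^{-2}$. Thus, for $\eta=\kappa/B^3$,
\[
P\left\{|H(X-X')|^2\ge1/(2B),\ |\ip HZ|<\eta\right\}\le B^3\eta=\kappa.
\]
By \eqref{eq-Z2}, there is a constant $\tau$ with $P(|\ip HZ|>\tau)+P(|\ip{\Theta_*}Z|>\tau)\le\kappa$. Consequently $Z$ falls with probability at least $2\kappa$ in the set
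\[
\mathcal E_H=\left\{z:\ \eta\le|\ip Hz|\le\tau,\ |\ip{\Theta_*}z|\le\tau\right\}.
\]
These sets are Boolean combinations of a fixed number of half-spaces in $\RR^{qd}$, so their VC dimension is at most $Cqd$. Over a class of VC dimension $\nu$, the expected largest difference between empirical and true probabilities is at most $C\sqrt{\nu/m}$ \citep[Section 8.3]{Vershynin18}. Hence, with probability at least $1-\delta/2$, every $\mathcal E_H$ contains at least $\kappa m$ of the $Z_i$.

Suppose that both events occur, and let $\Delta=\widehat\Theta(t)-\Theta_*\neq0$. Then $\Delta u=0$ and $\|\Delta\|\le2B^2$. For $Z_i\in\mathcal E_{\Delta/\|\Delta\|}$, we have $|\ip\Delta{Z_i}|\ge\eta\|\Delta\|$, and $|\ip{\Theta_*+s\Delta}{Z_i}|\le(1+2B^2)\tau$ for $0\le s\le1$. Taylor's formula gives
\[
1/m\ge L_1(\widehat\Theta(t))-L_1(\Theta_*)\ge-\|\nabla L_1(\Theta_*)\|\,\|\Delta\|+c\|\Delta\|^2.
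\]
Together with \eqref{eq-grad}, this proves the lemma. \epf

\medskip
\noindent{\it Proof of Theorem \ref{thm-slopes}.} Here $u^TX=1$. For $v\perp u$, Condition \ref{C3} gives
\[
\var(v^TX)=E\left[\{v-E(v^TX)u\}^TX\right]^2\ge|v|^2/B,
\]
so \eqref{eq-u} holds. Since $Zu=0$, the criterion $L_1$ does not depend on the first column of $\Theta$. Replacing the first column of $\check\Theta$ by $\Theta_0u$ therefore gives a valid $\widehat\Theta(t)$ for $t=\Theta_0u$, and Lemma \ref{lem-pair} applies. \epf

\subsection*{A.2\quad The Criterion Based on Near Ties and Theorem \ref{thm-upper}}

The function $\phi_0$ is bounded by $C$ and Lipschitz with constant $C$. By \eqref{eq-dom}, $Y$ has a density bounded by $C$, and $E|Y|^2\le B(B^{5/2}+qB)\le2qB^4$. Hence $P(|Y|\le R)\ge1/2$.

Let $\mathcal C$ be the set of pairs $(\Theta,\Omega)$ with $\|\Theta\|\le3B^2$ and with $\Omega$ symmetric and having eigenvalues in $[1/(2B),2B]$. This set is convex and bounded, and it contains $\gamma_0$ and all the candidates.

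\begin{lemma}\label{lem-ties}
Assume Conditions \ref{C1}--\ref{C4}. For nonrandom $\gamma,\gamma'\in\mathcal C$, we have:
\begin{itemize}
\item[(1)] $c\|\gamma-\gamma_0\|^2\le M(\gamma)-M(\gamma_0)\le C\|\gamma-\gamma_0\|^2$;
\item[(2)] $\big|E\{L_2(\gamma)-L_2(\gamma')\}-\{M(\gamma)-M(\gamma')\}\big|\le C\,\Gamma b\,\|\gamma-\gamma'\|$;
\item[(3)] $\var\{L_2(\gamma)-L_2(\gamma')\}\le C\zeta^2\|\gamma-\gamma'\|^2$.
\end{itemize}
\end{lemma}

\pf Write $\gamma-\gamma'=(\Delta,\Lambda)$, taking $\gamma'=\gamma_0$ in Part (1). Put $g(x)=(|\Delta x|^2+\|\Lambda\|^2)^{1/2}$. By \eqref{eq-mom},
\begin{equation}\label{eq-g}
Eg(X^\circ)^4\le C\|\gamma-\gamma'\|^4,\qquad Eg(X^\circ)^2\ge B^{-2}\|\gamma-\gamma'\|^2.
\end{equation}
Moreover,
\begin{equation}\label{eq-V}
\omega(a,a')\,\big|\ip{\gamma-\gamma'}{V(x,a,a')}\big|\le Cg(x).
\end{equation}

For Part (1), Proposition \ref{prop-1} and Taylor's formula give
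\begin{equation}\label{eq-taylor}
M(\gamma)-M(\gamma_0)=\frac1\alpha\int_0^1(1-s)\,E\left[\omega\,\phi_0(A-W_0X^\circ)\,\ell''(\ip{\gamma_s}V)\,\ip{\gamma-\gamma_0}V^2\right]ds,
\end{equation}
where $\gamma_s=\gamma_0+s(\gamma-\gamma_0)$, $\omega=\omega(A,A')$ and $V=V(X^\circ,A,A')$. The upper bound follows from \eqref{eq-g} and \eqref{eq-V}.

For the lower bound, consider the polynomials $f(y)=v^Ty-y^T\Lambda_1y/2$ with $\Lambda_1$ symmetric and $|v|^2+\|\Lambda_1\|^2=1$. For each of them, the set on which $f(a)=f(a')$ is Lebesgue null. They form a compact family, so the Lebesgue measure of
\[
\{(a,a'):\ |a|,|a'|\le R,\ |f(a)-f(a')|\le s\}
\]
tends to zero as $s\downarrow0$, uniformly in $f$. The pair $(A,A')$ has a density bounded by $C$, and $P(\omega=1)\ge1/4$. There is therefore a constant $s>0$ such that $P\{\omega=1,\ |f(A)-f(A')|>s\}\ge1/8$ for all these $f$. Rescaling, with $(v,\Lambda_1)$ proportional to $(\Delta x,\Lambda)$, we obtain
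\begin{equation}\label{eq-poly}
E\left[\omega\,\ip{\gamma-\gamma_0}{V(x,A,A')}^2\right]\ge c\,g(x)^2\qquad\text{for every }x.
\end{equation}
Let $\mathcal G=\{x:|W_0x|+|\Theta_0x|+|\Theta x|\le\tau\}$, where $\Theta$ is the first component of $\gamma$. By \eqref{eq-mom}, $P(X^\circ\notin\mathcal G)\le C/\tau^2$. For a large constant $\tau$, the Cauchy--Schwarz inequality and \eqref{eq-g} then give
\[
E\left\{g(X^\circ)^2I(X^\circ\in\mathcal G)\right\}\ge\|\gamma-\gamma_0\|^2/(2B^2).
\]
When $X^\circ\in\mathcal G$ and $\omega=1$, the factors $\phi_0$ and $\ell''$ in \eqref{eq-taylor} are at least $c$. Combining this with \eqref{eq-poly} proves Part (1).

For Part (2), integrate $Y_j$ out of \eqref{eq-L2} using \eqref{eq-law}. This shows that $EL_2(\gamma)$ is given by \eqref{eq-M} with $\phi_0(a-W_0x)$ replaced by
\[
\bar\phi(a,x)=\int K_b(h)\,1_S(a+h)\,\phi_0(a+h-W_0x)\,dh.
\]
Uniformly in $x$,
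\begin{equation}\label{eq-bias}
|\bar\phi(a,x)-\phi_0(a-W_0x)|\le Cb+C\int K_b(h)\,I(a+h\notin S)\,dh.
\end{equation}
For $|h|\le1$, the translation inequality for functions of bounded variation \citep[Chapter 3]{AFP00} gives
\[
\int_{|a|\le R}|1_S(a+h)-1_S(a)|\,da\le|h|\,|D1_S|\big(\{|y|<R+2\}\big)\le C\,\Gamma|h|.
\]
Since $A\in S$ almost surely and $A$ has a bounded density, $P(|A|\le R,\ A+h\notin S)\le C\Gamma|h|$. The right side of \eqref{eq-bias}, evaluated at $A$ and multiplied by $\omega$, thus has mean at most $C\Gamma b$. Part (2) now follows from $|\ell'|\le1$, \eqref{eq-g}, \eqref{eq-V} and the independence of $X^\circ$ and the anchors.

For Part (3), note that $L_2(\gamma)-L_2(\gamma')$ is a two-sample U-statistic in the anchor pairs and the observations $(X_j,Y_j)$. By \eqref{eq-V}, its kernel $\psi$ satisfies $|\psi|\le CK_b(Y-A)g(X)$. Its variance is at most
\[
\frac1mE\{E(\psi\mid A,A')\}^2+\frac1mE\{E(\psi\mid X,Y)\}^2+\frac1{m^2}E\psi^2.
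\]
By \eqref{eq-law} and the bound on $\phi_0$, we have $E(|\psi|\mid A,A')\le CEg(X^\circ)$. Since $A$ has a bounded density, $E(|\psi|\mid X,Y)\le Cg(X)$ and $E\psi^2\le Cb^{-q}Eg(X)^2$. By \eqref{eq-dom} and \eqref{eq-g}, the variance is at most $C\{m^{-1}+(m^2b^q)^{-1}\}\|\gamma-\gamma'\|^2$. As $m\ge cn$, Part (3) follows. \epf

\medskip
\noindent{\it Proof of Theorem \ref{thm-upper}.} We have
\[
\widehat W-W_0=\widehat\Omega^{-1}\{(\widehat\Theta-\Theta_0)-(\widehat\Omega-\Omega_0)W_0\}.
\]
For Part (1), it is therefore enough to show that $\|\widehat\gamma-\gamma_0\|\le Cr$, where $r=\zeta+\Gamma b$. Since $\mathcal C$ is bounded, we may assume that $n/d$ exceeds a large constant.

We first show that one candidate is accurate. Since $E|\bar X-EX|^2\le Cd/m$, we have $|\bar X-EX|^2\le1/(2B)$ with probability at least $1-\delta/3$. On this event, for $v\perp u$,
\[
\var(v^TX)=E(v^TX)^2-\{v^T(EX-\bar X)\}^2\ge|v|^2/(2B),
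\]
so \eqref{eq-u} holds. Condition on the data of Step 1. There is a point $(t_*,\Omega_*)\in\mathcal T$ within $C\zeta$ of $(\Theta_0u,\Omega_0)$. Indeed, the nearest lattice point will do if $q\zeta\le1/(2B)$, and $(0,I_q)$ will do otherwise. By Lemma \ref{lem-pair}, with probability at least $1-\delta/3$ the candidate $\gamma_*=(\widehat\Theta(t_*),\Omega_*)$ satisfies $\|\gamma_*-\gamma_0\|\le C\zeta$. We now condition also on the data of Step 2, and assume that these two events occur.

Let $\gamma$ be a candidate with $s=\|\gamma-\gamma_*\|\ge C_1r$, where $C_1\geq1$ is a large constant. Then $\|\gamma-\gamma_0\|\ge s/2$. By Parts (1) and (2) of Lemma \ref{lem-ties},
\[
E\{L_2(\gamma)-L_2(\gamma_*)\}\ge cs^2/4-C\zeta^2-C\Gamma bs\ge cs^2/8.
\]
By Part (3) and Chebyshev's inequality, each block has $L_2(\gamma)\le L_2(\gamma_*)$ with probability at most $C\zeta^2/s^2$. If $\gamma_*$ does not beat $\gamma$, this happens on at least $p+1$ of the $J$ independent blocks, which has probability at most $C(\zeta/s)^{2p+2}$.

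Because $\widehat\Theta(t)u=t$, two candidates are at least as far apart as their lattice points. For $s\ge\zeta$, at most $C(s/\zeta)^p$ candidates therefore lie within distance $s$ of $\gamma_*$. Summing over the shells $2^lC_1r\le s<2^{l+1}C_1r$, we find that $\gamma_*$ beats every candidate at distance at least $C_1r$, except with probability at most
\[
\sum_{l\ge0}C\left(\frac{\zeta}{2^lC_1r}\right)^{p+2}\le CC_1^{-p-2}.
\]
This is at most $\delta/3$ for large $C_1$. Outside the exceptional event, $D(\gamma_*)<C_1r$, whereas $D(\gamma)\ge C_1r$ for each candidate with $\|\gamma-\gamma_*\|\ge C_1r$. Hence $\|\widehat\gamma-\gamma_*\|<C_1r$, which proves Part (1).

For the bandwidth in Part (2), we have $b\le1$ and $\Gamma b=(n^2b^q)^{-1/2}=\rho_n$.

For Part (3), the set $\mathcal T$ has at most $Cn^{p/2}$ points, since $\zeta\ge n^{-1/2}$. The function $L_1$ is convex and Lipschitz with constant $\bar Z=m^{-1}\sum_i\|Z_i\|$, and the set \eqref{eq-feasible} is a Euclidean ball of radius $B^2$ in an affine subspace. The averaged projected gradient method thus reaches accuracy $1/m$ in $O(1+B^4\bar Z^2m^2)$ iterations, and $E\bar Z^2\le Cd$ by \eqref{eq-Z2}. Step 3 requires only evaluations of \eqref{eq-L2} and comparisons between candidates. \epf

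\subsection*{A.3\quad Proof of Theorem \ref{thm-lower}}

Take $\Omega_0=I_q$ and $X^\circ$ as in Part (2). Then $EX^\circ X^{\circ T}=I_d$, and $E(v^TX^\circ)^4\le3$ for unit vectors $v$. In all the models below, $X$ has the same distribution as $X^\circ$, $\|W_0\|\le1$, and $\alpha$ is bounded below by a constant depending on $q$. Conditions \ref{C1}--\ref{C3} therefore hold for $B\ge B_0$. We prove a lower bound for each term of $r_n$.

The first term is classical. Let $S=\RR^q$. Let the first row of $W_0$ have independent uniformly distributed entries $\pm\tau$, with $\tau=1/\{5\sqrt{\max(n,d)}\}$, and let the other rows be zero. Changing one sign gives a Kullback--Leibler divergence of $2n\tau^2\le0.08$, and hence a total variation distance of at most $0.2$. Each sign is thus estimated wrongly with probability at least $0.4$. It follows that, with probability at least $1/4$, at least a fifth of the signs are wrong. On that event, $\|\widetilde W-W_0\|\ge\tau\sqrt{d/5}=c\min(1,\sqrt{d/n})$.

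If $\rho_n<n^{-1/2}$, this completes the proof. Suppose from now on that $\rho_n\ge n^{-1/2}$. Put $\epsilon=c_1\min(1,\rho_n)$, where $c_1\le1/80$ is a small constant depending on $q$.

\medskip
\noindent{\it The two hypotheses.} Under $H_0$, let $W_0=0$ and $S=[0,1]^q$. The recorded response then has a distribution $P_0$ with density proportional to $\varphi_q$ on the cube. This density is at most $e^{q/2}$.

Under $H_1$, let the $(1,1)$ entry of $W_0$ be $\epsilon$ and the other entries zero. Partition the cube into $N^q$ cells of side $1/N$, where
\[
N=\lfloor\Gamma/(80\epsilon)\rfloor\ge\Gamma/(160\epsilon).
\]
Attach independent standard exponential variables $E_Q$ to the cells $Q$, and let
\[
S=\bigcup_Q\{y\in Q:\ \epsilon y_1\le E_Q\}.
\]
Given $S$, the recorded response has density proportional to $e^{\epsilon y_1}1_S(y)$ with respect to $P_0$. Put $u_S(y)=e^{\epsilon y_1}1_S(y)-1$. For $y$ in the cube, $P(y\in S)=e^{-\epsilon y_1}$, so
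\begin{equation}\label{eq-uS}
|u_S(y)|\le1,\qquad Eu_S(y)=0,\qquad Eu_S(y)^2=e^{\epsilon y_1}-1\le2\epsilon.
\end{equation}
Under both hypotheses, the covariates are independent of the response and have the same distribution.

We check that $S$ is admissible with high probability. Let $N_0$ be the number of cells with $E_Q<\epsilon$. Only these cells lose any points, and each loses a rectangular box. Since $EN_0\le\epsilon N^q$, the event $\mathcal A=\{N_0\le20\epsilon N^q\}$ has probability at least $0.95$. On $\mathcal A$, the Euclidean perimeter of $S$ is at most
\[
2q(1+N_0N^{1-q})\le2q(1+\Gamma/4).
\]
As $2q(2\pi)^{-q/2}\le0.8$ for all $q\ge1$, we get $\Per(S)\le\Gamma$. The cube itself satisfies the same bound. If $q=1$ and $\Gamma=k$, then $S$ consists of at most $1+N_0\le1+\lfloor k/4\rfloor\le k$ intervals. Finally, on $\mathcal A$ the volume removed from the cube is at most $20\epsilon$. Hence $\alpha\ge\frac34(2\pi e)^{-q/2}$, and $P_0(S)\ge1/2$ if $c_1$ is small.

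\medskip
\noindent{\it The distance between the hypotheses.} Let $\nu=100n$. Consider a Poisson process with intensity $\nu P_0$ under $H_0$, and with intensity $\nu(1+u_S)P_0$ given $S$ under $H_1$. Let $\chi^2$ be the chi-square divergence of the mixture under $H_1$ from the distribution under $H_0$. With $S'$ an independent copy of $S$, the formula for Poisson likelihood ratios gives
\[
1+\chi^2=E\exp\left(\nu\int u_Su_{S'}\,dP_0\right)=\prod_QEe^{T_Q},\qquad T_Q=\nu\int_Qu_Su_{S'}\,dP_0,
\]
because different cells are independent. Let $p_*=\max_QP_0(Q)$, so that $p_*\le C(\epsilon/\Gamma)^q$. By \eqref{eq-uS} and the Cauchy--Schwarz inequality,
\[
ET_Q=0,\qquad|T_Q|\le\nu p_*,\qquad ET_Q^2\le4\nu^2\epsilon^2P_0(Q)^2.
\]
Since $\epsilon\le c_1\rho_n$, $n^2\rho_n^{q+2}=\Gamma^q$ and $n\rho_n^2\ge1$,
\[
\nu p_*\le\frac{Cc_1^q}{n\rho_n^2}\le Cc_1^q,\qquad\nu^2\epsilon^2p_*\le Cc_1^{q+2}.
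\]
For small $c_1$ we have $|T_Q|\le1$, so that $Ee^{T_Q}\le1+ET_Q^2$, and
\[
1+\chi^2\le\exp(4\nu^2\epsilon^2p_*)\le1.04.
\]
The total variation distance is then at most $0.1$. The two error probabilities of any test of $H_0$ against $H_1$ sum to at least $0.9$.

\medskip
\noindent{\it Reduction to a test.} Suppose that $P(\|\widetilde W-W_0\|\ge\epsilon/2)<1/4$ under each of the admissible models above. Under $H_0$, and under $H_1$ on $\mathcal A$, the Poisson process has total intensity at least $50n$. By Chebyshev's inequality, it has fewer than $n$ points with probability at most $0.03$. When it has at least $n$ points, choose $n$ of them at random and attach independent covariates. This produces a sample from the corresponding truncated model. Reject $H_0$ if the $(1,1)$ entry of $\widetilde W$ is at least $\epsilon/2$. The two error probabilities of this test sum to at most
\[
(0.25+0.03)+(0.25+0.03+0.05)=0.61,
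\]
a contradiction. Hence $P(\|\widetilde W-W_0\|\ge\epsilon/2)\ge1/4$ under some admissible model. The larger of our two lower bounds is at least $c\min(1,r_n)$, and both constructions have the properties in Part (2). \epf

\end{document}
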